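\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{com}{Comment}
\newcommand{\C}{{\bf C}}
\newcommand{\D}{{\bf D}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Perturbations of weakly repelling periodic orbits\\
and the shape of hyperbolic components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the multiplier of a periodic orbit of $z^2+c$, as a function of $c$, has no critical values in a fixed annulus $1<|\rho|<1+\varepsilon$, whatever the period. A similar statement holds for all polynomials. We deduce that the hyperbolic components of the Mandelbrot set have uniformly bounded geometry. In particular, their diameters tend to zero and are square summable.
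\end{abstract}

\section{Introduction}
Given $\varepsilon>0$, call a periodic orbit of a polynomial {\it weakly repelling} if its multiplier $\rho$ satisfies
\begin{equation}\label{weak}
1<|\rho|<1+\varepsilon .
\end{equation}
Here $\rho$ is the derivative along the whole orbit, and the period is arbitrary.

Levin~\cite{Le14} derives the transversality of summable critical orbits from the contraction of the Ruelle operator. The same mechanism applies to multipliers of non-repelling orbits, see~\cite{Le11} and the last Comment of~\cite{Le14}. Near a repelling orbit the operator creates mass, and the argument stops. The conclusion can fail too: the primitive ninth roots of unity form a cycle of $z^2$ whose multiplier has zero derivative in the family $f_c(z)=z^2+c$.

We show that transversality survives under~(\ref{weak}), with $\varepsilon$ {\it independent of the period}. Here is the result for the quadratic family (for general polynomials, see Theorem~\ref{poly}). For a hyperbolic component $H$ of the Mandelbrot set, let $c_H:\D\to H$ be the inverse of the multiplier map. Put $k=1$ if $H$ is a satellite component, and $k=2$ if $H$ is primitive.

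\begin{theo}\label{main}
There are absolute constants $\varepsilon>0$ and $C>1$ with the following properties.

(a) If the multiplier of a periodic orbit of $f_c$ satisfies~(\ref{weak}), then $d\rho/dc\ne0$.

(b) For every hyperbolic component $H$, the map $c_H$ extends holomorphically to the disk $|\rho|<1+\varepsilon$, and
$$c_H(\rho)=c_H(1)+w_H(\rho)^k,$$
where $w_H$ is univalent in this disk.

(c) In the same disk,
$$C^{-1}|1-\rho|^{k-1}\diam H\le |c_H'(\rho)|\le C|1-\rho|^{k-1}\diam H .$$
\end{theo}

Thus every hyperbolic component is a disk or a cardioid up to bounded distortion, with no condition on its combinatorics. In the next statement, $\asymp$ means equality up to an absolute factor.

\begin{coro}\label{size}
(1) Every hyperbolic component $H$ contains a round disk of radius $\asymp\diam H$. Consequently,
$$\sum_H(\diam H)^2<\infty,$$
and $\diam H\to0$ as the period of $H$ tends to infinity.

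(2) The satellite $H_{l/q}$ attached to $H$ at the internal angle $l/q\in(0,1)$, in lowest terms, satisfies
$$\diam H_{l/q}\asymp \frac{(\sin\pi l/q)^{k-1}}{q^2}\,\diam H .$$

(3) If $H$ has period $p$ and center $c$, then
$$\frac1{\diam H}\asymp |(f_c^{p-1})'(c)|^2\,
\Big|\sum_{n=0}^{p-1}\frac1{(f_c^n)'(c)}\Big| .$$
\end{coro}

The last sum is the finite form of the transversality series of~\cite{Le14}.

\begin{coro}\label{ae}
For Lebesgue almost every $c\in\C$, the map $f_c$ has only finitely many periodic orbits with $|\rho|<1+\varepsilon$.
\end{coro}

We add some remarks on earlier work. The map $c_H$ and its extension to some neighborhood of $\overline\D$, depending on $H$, go back to Douady, Hubbard and Sullivan, see~\cite{DH},~\cite{Mi00}. The closest result to Theorem~\ref{main} is due to Levin~\cite{Le09}. He extends $c_H$ to an explicit domain, which shrinks to $\D$ as the period grows. The critical points of multipliers, and their bearing on the shape of hyperbolic components, are studied in~\cite{BG} and~\cite{FG}. The nearly universal shape of the components is an old experimental observation, cf.~\cite{Mi89}. To our knowledge, no bound valid for all periods was known. The same applies to the statement $\diam H\to0$, which would follow from local connectivity of the Mandelbrot set; see~\cite{Du} for the state of that conjecture.

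The infinitesimal form of Corollary~\ref{size}(2) is the formula~(\ref{GM}) below, from~\cite{GM}. The Pommerenke--Levin--Yoccoz inequality~\cite{Hu} bounds the multiplier on a whole limb, with a constant proportional to the period. Renormalization gives uniform bounds for neutral fixed points~\cite{DL} and for certain cascades of satellites~\cite{CS}. We do not use renormalization.

The proof has three components.

{\bf (i)} If the differential of the multiplier vanishes, an identity from~\cite{Le09},~\cite{Le11} gives a fixed point $B$ of the Ruelle operator with double poles on the orbit. Thurston's contraction principle~\cite{DH93}, in its form for double poles~\cite{Ep},~\cite{Le11}, bounds the cancellation in $B$ by $2\pi\log|\rho|$ per pole. This step is known.

{\bf (ii)} If the period is $p$, then $B$ has $O(p)$ zeros and $f^p$ has $O(p)$ critical values. So the flat geometry of $B$ near a typical pole has bounded complexity. This excludes multipliers close to an irrational rotation.

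{\bf (iii)} Near a root of unity, some iterate $g$ has multiplier $e^\tau$ with $\tau$ small. We truncate $|B|$ by a multiple of the density $|g'(z)|/|g(z)-z|^2$. Approximating such a map by the vector field $g(z)-z$ is standard in parabolic implosion, see e.g.~\cite{Ou}. The key new point is that the density is invariant up to an error controlled by the number of critical values. The truncation replaces a bound of order $|\tau|$ by one of order $|\tau|^2$, which is too small to be true.

\begin{com}
We do not estimate whole limbs, and we do not prove local connectivity of the Mandelbrot set. The number $\varepsilon$ comes from a compactness argument and is not explicit. The proof uses that the maps are polynomials, notably in Lemmas~\ref{two} and~\ref{ext}.
\end{com}

{\it Notation.} $D(a,r)$ is an open disk, $\D=D(0,1)$, and integrals without a differential are taken against area. $V(g)$ is the set of finite critical values of a polynomial $g$. Thus $V(g^m)=\bigcup_{j<m}g^j(V(g))$. For a holomorphic map $Z$ we write $Z^*B=(B\circ Z)(Z')^2$ if $B$ is meromorphic, and $Z^*u=(u\circ Z)|Z'|^2$ if $u$ is a non-negative density.

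\section{Polynomials}
\subsection{Polynomial spaces and an operator identity}
Let $f$ be a monic centered polynomial of degree at least two. Let $\Pi_f$ consist of the nearby monic centered polynomials of that degree whose critical points have the same multiplicities. It is a manifold, and the values $v_j$ at the distinct critical points are coordinates on it (\cite{Le11}, Proposition~1). For $f=f_c$ this is the quadratic family, with $v_1=c$.

The Ruelle operator of $f$ is
$$T_fB(x)=\sum_{f(y)=x}\frac{B(y)}{f'(y)^2}.$$
Note that $T_{f^m}=T_f^m$. To a periodic orbit $O$ of exact period $p$ and multiplier $\rho\neq0,1$ one associates the function
$$B_O(z)=\sum_{b\in O}\left(\frac1{(z-b)^2}+
\frac{(f^p)''(b)}{\rho(1-\rho)}\,\frac1{z-b}\right).$$
We use the following identity of Levin~\cite{Le11} (see~\cite{Le09} for $f_c$):
\begin{equation}\label{ident}
B_O(z)-T_fB_O(z)=\frac1\rho\sum_j\frac{\partial\rho}{\partial v_j}\,\frac1{z-v_j}.
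\end{equation}

\subsection{Main result}
\begin{theo}\label{poly}
For every $\nu$ there is $\varepsilon(\nu)>0$ as follows. If $\#V(f)\le\nu$ and $O$ is a periodic orbit of $f$ with $1<|\rho|<1+\varepsilon(\nu)$, then the differential of $\rho$ on $\Pi_f$ is non-zero at $f$.
\end{theo}

The constant depends neither on the period nor on the degree. We deduce the theorem from a statement about fixed points of the operator.

\begin{defi}
An invariant triple $(g,O,B)$ with exponent $\tau$, $\re\tau>0$, consists of a polynomial $g$ of degree at least two, a set $O$ of $p\ge1$ fixed points of $g$, each of multiplier $e^\tau$, and a rational function $B$ with $T_gB=B$. We require that $B(\infty)=0$, that all poles of $B$ lie in $O$, and that $(z-b)^2B(z)\to1$ at each $b\in O$.
\end{defi}

In this case $(g^m,O,B)$ is an invariant triple with exponent $m\tau$.

\begin{theo}\label{triple}
Let $(g_n,O_n,B_n)$ be invariant triples with exponents $\tau_n$, such that $\#V(g_n)\le\nu\,\#O_n$ for a fixed $\nu$. Then:

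(a) $\tau_n$ does not tend to $0$;

(b) $\tau_n$ does not tend to a number $i\theta$ with $\theta/2\pi$ real and irrational.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{poly}]
Otherwise there are counterexamples $(f_n,O_n)$ of periods $p_n$ with $\rho_n\to e^{i\theta}$. By~(\ref{ident}), the triples $(f_n^{p_n},O_n,B_{O_n})$ are invariant, and $\#V(f_n^{p_n})\le\nu p_n$. If $\theta/2\pi$ is irrational, this contradicts part (b). If $e^{im\theta}=1$ for some $m\ge 1$, it contradicts part (a) for the maps $f_n^{mp_n}$, with $m\nu$ in place of $\nu$.
\end{proof}

Theorem~\ref{triple} is proved in Sections~\ref{parta} and~\ref{partb}. The rest of this section prepares for it.

\subsection{Cancellation}
Let $(g,O,B)$ be an invariant triple. Its {\it cancellation density} is
$$\kappa(x)=\sum_{g(y)=x}\frac{|B(y)|}{|g'(y)|^2}-|B(x)|\ \ge0 .$$
Put $N_\delta=\bigcup_{b\in O}D(b,\delta)$. For small $\delta$ we have $N_\delta\subset g(N_\delta)$, and
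\begin{equation}\label{flux}
\lim_{\delta\to0}\int_{g(N_\delta)\setminus N_\delta}|B|=2\pi p\re\tau .
\end{equation}

\begin{lem}\label{mass}
$\int_\C\kappa\le2\pi p\re\tau$, and $B(z)=O(z^{-3})$ at infinity.
\end{lem}
\begin{proof}
For large $R$, the $g$-preimage of $D(0,R)\setminus g(N_\delta)$ is contained in $D(0,R^{2/3})\setminus N_\delta$. A change of variables gives
$$\int_{D(0,R)\setminus g(N_\delta)}\kappa+\int_{R^{2/3}<|z|<R}|B|
\le\int_{g(N_\delta)\setminus N_\delta}|B| .$$
Let $\delta\to0$ and then $R\to\infty$. The second integral stays bounded only if $B=O(z^{-3})$.
\end{proof}

Suppose $Z$ is a local flat coordinate, that is, $Z^*B=1$. For a local holomorphic solution $\psi$ of $g\circ\psi=Z$ we always write
$$A=\psi^*B,\qquad Q=1-A .$$
These functions are holomorphic, because $Z$ omits $O$ and hence so does $\psi$. Away from critical values, summation over all solutions $\psi$ gives $\sum A=1$ and $\sum|A|=1+Z^*\kappa$. Therefore each solution satisfies
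\begin{equation}\label{point}
|A|\le1+Z^*\kappa,\qquad |Q|-\re Q\le |Q|+|A|-1\le Z^*\kappa .
\end{equation}

\subsection{Flat coordinates}
The next lemma collects standard facts on trajectories of $B(z)dz^2$, cf.~\cite{St}. A {\it slit} in the cylinder $\C/2\pi i\Z$ is a horizontal half-line $w_0+[0,\infty)$, and $w_0$ is its {\it tip}.

\begin{lem}\label{flat}
For every $b\in O$ there are a domain $U_b$, which is the cylinder minus finitely many slits, and a holomorphic map $Z_b:U_b\to\C\setminus O$ with $Z_b^*B=1$, such that:

(1) For $\re w\ll0$, $Z_b$ is a univalent function of $e^w$ which takes the value $b$ at $e^w=0$. When $w$ tends to a tip horizontally from the left, $Z_b(w)$ tends to a zero of $B$ or to $\infty$.

(2) There are at most $6p$ slits in total. Each point has at most two preimages under all the maps $Z_b$ together.

(3) $Z_b$ is injective on the projection of any convex open set that avoids the slits.

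(4) On a horizontal strip free of slits, $Z_b(w)=b'+\beta e^{-w}(1+o(1))$ as $\re w\to+\infty$, for some $b'\in O$ and $\beta\ne0$.

(5) Each $U_b$ has at least one slit.
\end{lem}
\begin{proof}
Call the zeros of $B$ and the point $\infty$ singular. The orders $j$ of $B\,dz^2$ at these points add up to $2p-4$, and $j\ge-1$ at $\infty$ by Lemma~\ref{mass}. A point of order $j$ has $j+2$ horizontal directions. So the singular points have at most $3(2p-4)+4\le6p$ such directions.

Near $b$ there is a coordinate $\zeta_b$ with $B\,dz^2=d\zeta_b^2/\zeta_b^2$. Put $Z_b(w)=\zeta_b^{-1}(e^w)$, and continue this solution of $B(Z)(Z')^2=1$ to the right along horizontal lines. The points of $O$ are at infinite flat distance, so the continuation stops only when the trajectory reaches a singular point. This defines the slits. A point together with a horizontal direction determines the past of a trajectory. This gives (1) and (2).

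For the same reason, if $Z_b(w)=Z_b(w')$ at distinct points of the cylinder, the two directions are opposite. Then $Z_b(w+u)=Z_b(w'-u)$. In a convex set this identity continues to $u=(w'-w)/2$ and produces a zero of $Z_b'$, which is impossible. This proves (3).

Every right half of a strip has infinite area, while $|B|$ is integrable outside small disks $\{|\zeta_{b'}|<\delta\}$. By (2), some trajectory of the strip enters one of these disks from outside. It then runs radially to $b'$, so that $Z_b(w)=\zeta_{b'}^{-1}(e^{{\rm const}-w})$ far to the right. This proves (4). If there were no slit, $Z_b$ would be bounded on the whole cylinder, hence constant.
\end{proof}

\subsection{The radius of univalence}
Here $g$ is any polynomial of degree at least two. Let $r(z)$ be the radius of the largest disk centered at $z$ on which $g$ is univalent, with $r=0$ at critical points. This function is $1$-Lipschitz. Put
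$$S=\left\{z:\ \tfrac34\le|g'(z)|\le\tfrac43,\ \ |g(z)-z|\le r(z)/100\right\}.$$

\begin{lem}\label{two}
There is an absolute constant $C$ such that, for every $z\in S$, the disk $D(z,Cr(z))$ contains two points of $V(g^2)$ at distance at least $r(z)/C$ from each other.
\end{lem}
\begin{proof}
Let $\varphi$ be the branch of $g^{-1}$ sending $x=g(z)$ to $z$, and let $D(x,R)$ be the largest disk to which it extends. By Koebe's theorem, $3/16\le R/r(z)\le16/3$. The boundary of this disk contains a critical value $v$ at which $\varphi$ is singular. After an affine conjugacy, $v=0$ and $x=1$, so that $|z-1|<1/10$. It suffices to show that $V(g^2)$ meets the annulus $\{1/n<|y|<n\}$ for an absolute $n$.

Suppose $(g_n,z_n,\varphi_n)$ is a counterexample for each $n$. The component of the preimage of this annulus through $z_n$ covers it with some degree $d_n$. If $d_n=1$, the argument principle shows that $\varphi_n$ extends to $D(0,n)$, contrary to the choice of $v$. So, along a subsequence, either $d_n=d\ge2$ or $d_n\to\infty$.

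In the first case the maps $u\mapsto\varphi_n(u^d)$ are univalent on annuli exhausting $\C\setminus\{0\}$. Their values at $1$ are bounded, and their derivatives there are bounded above and below. A subsequence converges to $a+bu$ or $a+b/u$, with $b\neq0$. By the argument principle the image of the unit circle is positively oriented, so the limit is $a+bu$. Hence $g_n(y)\to((y-a)/b)^d$ locally uniformly off $a$, and then in $\C$ by the maximum principle.

In the second case the maps $u\mapsto\varphi_n(e^u)$ are univalent on disks exhausting $\C$. A subsequence converges to an affine map, and $g_n(y)\to\exp((y-a)/b)$.

The point $g_n(0)$ belongs to $V(g_n^2)$ and has a finite limit, which must therefore be $0$. Thus the limit map is $(y/b)^d$. But then $\lim|g_n'(z_n)|=d/\lim|z_n|\ge 20/11>4/3$, a contradiction.
\end{proof}

\begin{coro}\label{count}
(1) $\int_S r^{-2}\le C\,\#V(g)$, with an absolute constant $C$.

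(2) For each $\delta>0$, at most $C(\delta)\#V(g)$ fixed points of $g$ have a multiplier with $1\le|\rho|\le4/3$ and $|\rho-1|\ge\delta$.
\end{coro}
\begin{proof}
We may assume $S\ne\emptyset$. Then $Y=\C\setminus V(g^2)$ is hyperbolic, and its hyperbolic area is at most $4\pi\#V(g)$. For $z\in S$, compare $Y$ with the complement of the two points from Lemma~\ref{two}. This shows that the hyperbolic density of $Y$ is at least $1/(Cr(z))$ on $D(z,r(z))\cap Y$, and (1) follows.

A fixed point $z$ as in (2) belongs to $S$. By Koebe's theorem, $|g'-\rho|<\delta$ on $D(z,\gamma r(z))$, where $\gamma=\gamma(\delta)\in(0,1)$. So this disk contains no other fixed point. The disks $D(z,\gamma r(z)/2)$ are therefore disjoint, and each has hyperbolic area at least $\gamma^2/C$.
\end{proof}

\section{The quadratic family}
\subsection{Hyperbolic components}
We recall some classical facts, see~\cite{DH} and~\cite{Mi00}, \S6. Let $H$ have period $p$. The conformal map $c_H$ extends holomorphically to a neighborhood of $\overline\D$. For $\rho\ne1$ in this neighborhood, $f_{c_H(\rho)}$ has an orbit of exact period $p$ and multiplier $\rho$, which depends continuously on $\rho$. The function $c_H'(\rho)/(1-\rho)^{k-1}$ is holomorphic and has no zeros on $\overline\D$.

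For $q\ge 2$, the point $c_H(e^{2\pi il/q})$ is the root $c_{H_{l/q}}(1)$ of a satellite component $H_{l/q}$ of period $pq$, and by~\cite{GM},
\begin{equation}\label{GM}
|c'_{H_{l/q}}(1)|=q^{-2}\,|c_H'(e^{2\pi il/q})| .
\end{equation}
Indeed, if $\lambda$ and $\mu$ are the multipliers of the colliding orbits of periods $p$ and $pq$, the sum of indices $1/(1-\lambda^q)+q/(1-\mu)$ stays bounded at the collision.

\subsection{Proof of Theorem~\ref{main}}\label{prmain}
Part (a) is Theorem~\ref{poly} with $\nu=1$. Put $\varepsilon_0=\min(\varepsilon(1),1/3)$.

\paragraph{Extension.}
Let $\mathcal X$ be the set of pairs $(c,O)$, where $O$ is an orbit of $f_c$ of exact period $p$ with multiplier in the annulus $1<|\rho|<1+\varepsilon_0$. It is a complex curve with local coordinate $c$. The multiplier maps $\mathcal X$ properly to the annulus. Indeed, multipliers tend to infinity with $c$, and the period can drop in a limit only if the multiplier tends to $1$. By (a), this map is a covering.

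The component $H$ provides a section of the covering over a thin annulus adjacent to the unit circle. The section extends to the whole annulus. Thus $c_H$ extends to $D(0,1+\varepsilon_0)$, and $c_H'$ has no zeros there outside $\overline\D$.

\paragraph{Compactness.}
Let $\Omega=D(0,1+\varepsilon_0)\setminus\overline{D(1,\varepsilon_0/4)}$. Since $\#V(f_c^p)\le p$, Corollary~\ref{count}(2) bounds the number of orbits of exact period $p$ with multiplier in $\Omega\setminus\D$ by an absolute constant. So $c_H$ takes each value a bounded number of times in $\Omega$. Put
$$h_H=\frac{c_H-c_H(0)}{c_H'(0)} .$$
These functions are univalent in $\D$, hence locally bounded there. From any sequence of them, extract a subsequence for which the preimages of $0$ and $1$ in $\Omega$ converge. By Montel's theorem it is locally bounded in $\Omega$ off a finite set. By the maximum principle it is locally bounded in all of $D(0,1+\varepsilon_0)$.

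So the family $\{h_H\}$ is precompact. The functions $h_H'(\rho)/(1-\rho)^{k-1}$ have no zeros and equal $1$ at the origin. By Hurwitz's theorem,
\begin{equation}\label{der}
|c_H'(\rho)|\asymp|1-\rho|^{k-1}|c_H'(0)|,\qquad|\rho|\le1+\varepsilon_0/2 .
\end{equation}
Also $H\supset D(c_H(0),|c_H'(0)|/4)$. Hence $\diam H\asymp|c_H'(0)|$, and (c) follows.

\paragraph{Univalence.}
Let $h=\lim h_{H_n}$, where all $H_n$ have the same $k$. We claim that $h$, which is univalent in $\D$, is injective on $\overline\D$.

Suppose $h(\rho_1)=h(\rho_2)=P$ with $\rho_1\ne\rho_2$. The parts of $\D$ near $\rho_1$ and $\rho_2$ have disjoint images, each of lower density at least $1/2$ at $P$. Thus both points lie on the circle, and $h(\D)$ has density $1$ at $P$. We may assume $\rho_1\ne1$.

Take $\lambda=e^{2\pi il/q}$ close to $\rho_1$. Apply the affine normalization of $H_n$ to the parametrization of its $l/q$-satellite, and pass to a limit. By~(\ref{GM}) and~(\ref{der}) we obtain a map $s$, holomorphic near $\overline\D$ and univalent in $\D$, with
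$$s(1)=h(\lambda),\qquad s(\D)\cap h(\D)=\emptyset .$$
On $\overline\D$ its derivative is comparable to $q^{-2}$, with constants depending only on $\rho_1$.

If $\rho_1$ is a root of unity, take $\lambda=\rho_1$. Then $s(\D)$ has lower density at least $1/2$ at $P$. Otherwise take $q\to\infty$ with $|\lambda-\rho_1|\le2\pi q^{-2}$. Then $s(\D)$ lies within $O(q^{-2})$ of $P$ and has area comparable to $q^{-4}$. In both cases $h(\D)$ cannot have density $1$ at $P$. The claim is proved.

It follows that $w=(h-h(1))^{1/k}$ is holomorphic near $\overline\D$, and is injective with non-zero derivative on $\overline\D$. So $w$ is univalent in a larger disk. Then, for some $\delta>0$ and all large $n$, the functions $(h_{H_n}-h_{H_n}(1))^{1/k}$ are holomorphic and univalent in $D(0,1+\delta)$. Since every sequence of components has such a subsequence, (b) holds with an absolute $\varepsilon\le\varepsilon_0/2$. \qed

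\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary~\ref{size}]
The disks $D(c_H(0),|c_H'(0)|/4)$ are disjoint and lie in $\{|c|\le2\}$, which gives (1). Part (2) follows from~(\ref{GM}) and~(\ref{der}). For (3), at the center we have
$$\frac1{c_H'(0)}=2(f_c^{p-1})'(c)\,\frac{d}{dc}f_c^p(0),\qquad
\frac d{dc}f_c^p(0)=(f_c^{p-1})'(c)\sum_{n=0}^{p-1}\frac1{(f_c^n)'(c)} .$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ae}]
Every component of the covering $\mathcal X$ of Subsection~\ref{prmain} is the section given by some $H$. To see this, lift a radial segment ending at $\rho=-1$. The lift ends at an orbit of exact period $p$ with multiplier $-1$, hence at a point $c_H(-1)$, and near its end it follows the section of $H$.

So each orbit satisfying~(\ref{weak}) puts $c$ in a set $c_H(D(0,1+\varepsilon))$, where $H$ has the same period. These sets have areas $O((\diam H)^2)$. By Corollary~\ref{size}(1) and the Borel--Cantelli lemma, almost every $c$ lies in finitely many of them. Finally, $f_c$ has at most one non-repelling orbit in $\C$.
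\end{proof}

\section{Part (a) of Theorem~\ref{triple}}\label{parta}
\subsection{An almost invariant density}
For a polynomial $g$ of degree at least two put
$$X(z)=g(z)-z,\qquad t=(X')^2-2XX'' .$$
The function $t$ varies slowly where $X$ is small, since $t'=-2XX'''$. Fix a small absolute constant $\eta>0$ and let
$$\Sigma=\{z:\ |X(z)|<3\eta\,r(z),\ \ |t(z)|<3\eta\}.$$
Let $\alpha$ be equal to $1$ on $[0,1]$, equal to $0$ on $[2,\infty)$, and linear on $[1,2]$. Define
$$\chi=\alpha\Big(\frac{|X|}{\eta r}\Big)\,\alpha\Big(\frac{|t|}{\eta}\Big),\qquad
\omega=\chi\,\frac{|g'|}{|X|^2}.$$
Both functions vanish outside $\Sigma$. We ignore the finitely many points where $r=0$ or $X=0$.

\begin{lem}\label{dens}
The map $g$ is injective on $\Sigma$, and
$$\int_\Sigma|g^*\omega-\omega|\le C\,\#V(g)$$
with an absolute constant $C$.
\end{lem}
\begin{proof}
Suppose $z,z'\in\Sigma$, $g(z)=g(z')$ and $r(z')\le r(z)$. Then $|z-z'|<6\eta r(z)$, so $z=z'$.

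Fix $z\in\Sigma$, and write $r=r(z)$ and $u=|X(z)|/r$. Bieberbach's inequality $|g''(z)|\le4|g'(z)|/r$ gives
$$|X'(z)|^2\le3\eta+24\eta(1+|X'(z)|).$$
For small $\eta$ this implies $|X'(z)|\le1/100$, so $\Sigma\subset S$. By Koebe's theorem, $g''=O(1/r)$ and $g'''=O(1/r^2)$ on $D(z,r/2)$. Hence $|X'|\le1/50$ on the segment $I=[z,g(z)]$, and $|X-X(z)|\le|X(z)|/50$ on $I$.

First we show that $\chi(g(z))-\chi(z)=O(u^2)$. Integration of $t'$ over $I$ gives $t(g(z))-t(z)=O(u^2)$, which settles the second factor of $\chi$. If $u\le\eta/2$, the first factor equals $1$ at both $z$ and $g(z)$. If $u>\eta/2$, it changes by at most $1\le4u^2/\eta^2$.

Next put $\beta_0=g'(z)$, $\beta_1=g'(g(z))$ and $\beta=X(g(z))/X(z)$. The number $\beta$ is the mean of $g'$ over $I$. So $\beta=(\beta_0+\beta_1)/2+O(u^2)$, while $\beta_1-\beta_0=O(u)$. For $\omega_0=|g'|/|X|^2$ we get
$$\frac{g^*\omega_0(z)}{\omega_0(z)}=\frac{|\beta_0\beta_1|}{|\beta|^2}=1+O(u^2).$$
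Altogether $|g^*\omega-\omega|\le Cu^2/|X|^2=C/r^2$ at $z$. Now apply Corollary~\ref{count}(1).
\end{proof}

\subsection{Truncation}
\begin{prop}\label{trunc}
Let $(g,O,B)$ be an invariant triple whose exponent $\tau$ is smaller in modulus than a suitable absolute constant. For $s\ge4|\tau|^2$ put
$$E_s=\{z\in\Sigma:\ |B|\le s\omega,\ \ |g^*B|\le s\omega\}.$$
Then
$$\int_{E_s}|g^*B-B|\le Cs\,\#V(g).$$
\end{prop}
\begin{proof}
Put $\Delta=|g^*B|-|B|$. Separate the term $y=z$ in the sums defining $\kappa(g(z))$ and $T_gB(g(z))$. The triangle inequality gives
$$g^*\kappa\ge|g^*B-B|-\Delta\ge\max(0,-\Delta).$$
The truncated difference $\Delta_s=\min(|g^*B|,s\omega)-\min(|B|,s\omega)$ lies between $0$ and $\Delta$, and equals $\Delta$ on $E_s$. Therefore
$$g^*\kappa\ge{\bf1}_{E_s}|g^*B-B|-\Delta_s .$$
Let $\Phi=\min(|B|,s\omega)$. Then $\Delta_s$ differs from $g^*\Phi-\Phi$ by at most $s|g^*\omega-\omega|$, so
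\begin{equation}\label{key}
{\bf1}_{E_s}|g^*B-B|\le g^*\kappa+(g^*\Phi-\Phi)+s|g^*\omega-\omega| .
\end{equation}

We integrate~(\ref{key}) over $\Sigma\setminus N_\delta$. Since $g$ is injective on $\Sigma$, the first term on the right contributes at most $2\pi p\re\tau$, by Lemma~\ref{mass}.

Near $b\in O$ we have $\chi=1$ and $\omega\sim|e^\tau|\,|e^\tau-1|^{-2}|z-b|^{-2}$. So $\Phi=|B|$ near $O$, and $N_\delta\subset\Sigma$ for small $\delta$. The set $g(\Sigma\setminus N_\delta)$ is disjoint from $g(N_\delta)$. Also, $\Phi$ vanishes outside $\Sigma$ and is integrable outside $N_\delta$. Hence
$$\int_{\Sigma\setminus N_\delta}(g^*\Phi-\Phi)\le
\int_{\C\setminus g(N_\delta)}\Phi-\int_{\C\setminus N_\delta}\Phi
=-\int_{g(N_\delta)\setminus N_\delta}|B| .$$
By~(\ref{flux}) this tends to $-2\pi p\re\tau$ as $\delta\to0$, and so cancels the first term. The last term is bounded by Lemma~\ref{dens}.
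\end{proof}

\subsection{Proof of Part (a) of Theorem~\ref{triple}}
Let $(g,O,B)$ be an invariant triple with $\#V(g)\le\nu p$. We obtain a contradiction if $|\tau|$ is small. All constants below depend only on $\nu$.

The idea is to follow $g$ along a flat strip joining two poles. Both poles repel, so $g$ moves the two ends of the strip in opposite directions. Proposition~\ref{trunc} will not allow this reversal.

\paragraph{Strips.}
Cut the domains $U_b$ along all horizontal lines that contain a slit or a $Z_b$-preimage of a critical value of $g$. By Lemma~\ref{flat} we get at most $(6+2\nu)p$ strips. Their total width is $2\pi p$, and each has width at most $2\pi$. So at least $p/2$ of them have width at least $2h$, where $2h=\pi/(6+2\nu)$. Their images cover each point at most twice. By Lemma~\ref{mass}, at least $p/4$ of them also satisfy
\begin{equation}\label{good}
\int_{\rm strip}Z_b^*\kappa\le32\pi|\tau| .
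\end{equation}
Call these strips good.

After narrowing and translating, a good strip is $\Pi=\{|\im w|<h\}$, and $Z=Z_b$ is univalent on it. Since $Z(\Pi)$ contains no critical value, the branch of $g^{-1}$ fixing $b$ gives a univalent solution $\psi$ of $g\circ\psi=Z$ on $\Pi$. Define $A$ and $Q$ as in~(\ref{point}). Far to the left,
\begin{equation}\label{Y}
\psi(w)=Z(w-Y(w)),\qquad Y'=1-\sqrt{1-Q},
\end{equation}
where $Y\to\tau$ and $Q\to0$ as $\re w\to-\infty$.

Continue $Y$ along the real axis by the second equation. Let $x_0\le+\infty$ be maximal such that
\begin{equation}\label{boot}
|Q(x)|\le|\tau|,\qquad|Y(x)-\tau|\le|\tau|\qquad\mbox{for all real }x<x_0 .
\end{equation}
Let $\Pi'$ be the $h/4$-neighborhood of $(-\infty,x_0)$.

\paragraph{The set $\psi(\Pi')$ lies in $E_s$.}
For $x<x_0$, use~(\ref{point}),~(\ref{good}) and the mean value property:
$$\int_{D(x,h)}|Q|\le32\pi|\tau|+\pi h^2\re Q(x)\le C|\tau| .$$
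So $Q=O(|\tau|)$ in the $h/2$-neighborhood of $(-\infty,x_0)$. The function $Y$ continues to this neighborhood, $Y$ and $Y'$ are $O(|\tau|)$ there, and~(\ref{Y}) persists.

Let $w\in\Pi'$, $z=\psi(w)$ and $\ell=|Z'(w)|$. Koebe's theorems for $Z$ and $\psi$, together with~(\ref{Y}), give
$$|\psi'(w)|=\ell(1+O(|\tau|)),\quad g'(z)=1+O(|\tau|),\quad
|X(z)|\le C\ell|\tau|,\quad r(z)\ge\ell/C .$$
Thus $|X(z)|/r(z)$ and $t(z)$ are $O(|\tau|)$. It follows that $\chi(z)=1$ and $\omega(z)\ge1/(C\ell^2|\tau|^2)$. On the other hand, $|B(z)|$ and $|g^*B(z)|$ are at most $2/\ell^2$. Hence there is $K=K(\nu)\ge4$ such that, for $s=K|\tau|^2$ and every good strip, $\psi(\Pi')\subset E_s$ up to a finite set.

\paragraph{End of the proof.}
We have $\psi^*(g^*B-B)=Q$. The sets $\psi(\Pi')$ cover each point at most twice, because their $g$-images do. By Proposition~\ref{trunc}, one of the good strips satisfies
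$$\int_{\Pi'}|Q|\le C|\tau|^2 .$$
For this strip, the mean value inequality on the disks $D(x,h/4)$ gives
$$\sup_{x<x_0}|Q(x)|\le C|\tau|^2,\qquad
\sup_{x<x_0}|Y(x)-\tau|\le\int_{-\infty}^{x_0}|Q(x)|\,dx\le C|\tau|^2 .$$
For small $|\tau|$ this strictly improves~(\ref{boot}). So $x_0=+\infty$, and $Y=\tau+O(|\tau|^2)$ on the whole real axis.

Let $b'$ be the pole at the right end of the strip. By~(\ref{Y}), $g$ sends $Z(x-Y(x))$ to $Z(x)$. Lemma~\ref{flat}(4) now gives
$$e^\tau=g'(b')=\lim_{x\to+\infty}\frac{Z(x)-b'}{Z(x-Y(x))-b'}
=\lim_{x\to+\infty}e^{-Y(x)} .$$
Therefore $e^{2\tau}=1+O(|\tau|^2)$. This is impossible for small $\tau\ne0$. \qed

\section{Part (b) of Theorem~\ref{triple}}\label{partb}
\subsection{Continuation across critical values}
If the cancellation is small, an inverse branch with $A$ close to $1$ is not stopped by a bounded number of critical values.

\begin{lem}\label{ext}
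Let $(g_n,O_n,B_n)$ be invariant triples, and let $Z_n:D(0,2r)\to\C$ be univalent maps with $Z_n^*B_n=1$. Suppose that the number of critical values of $g_n$ in the image of $Z_n$ is bounded, and that $\int Z_n^*\kappa_n\to0$. Let $\psi_n$ solve $g_n\circ\psi_n=Z_n$ in the left half of the disk, and suppose $A_n=\psi_n^*B_n\to1$ locally uniformly there.

Then, for large $n$, $\psi_n$ extends holomorphically to $D(0,r)$, and $A_n\to1$ uniformly on $D(0,r)$.
\end{lem}
\begin{proof}
It suffices to prove this for a subsequence of any given subsequence. So we may assume that a fixed annulus $r'<|w|<r''$, with $r<r'<r''<2r$, contains no $Z_n$-preimage of a critical value. Continue $\psi_n$ to the universal cover of this annulus. The functions $A_n$ are locally bounded there by~(\ref{point}). By Vitali's theorem, $A_n\to1$ locally uniformly.

Suppose $\psi_n$ changes after one turn. Then on a fixed small disk two different solutions have $A$ close to $1$, so $Z_n^*\kappa_n\ge1/2$ there. This is impossible for large $n$. Hence $\psi_n$ is single-valued on the annulus.

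Fix a concentric circle $\Gamma$ in the annulus. The polynomial $g_n$ maps the Jordan curve $\psi_n(\Gamma)$ homeomorphically onto $Z_n(\Gamma)$. By the argument principle, it maps the inside of the first curve conformally onto the inside of the second. So $\psi_n$ extends to the inside of $\Gamma$, and $A_n\to1$ there by the maximum principle.
\end{proof}

\subsection{Proof of Part (b) of Theorem~\ref{triple}}
Suppose $\tau_n\to i\theta$, with $\theta/2\pi$ irrational. We will find a regular point of $B_n$ which a nearly isometric inverse branch sends to a singular one.

\paragraph{Choice of a pole and of an iterate.}
Fix $M$ such that every angle is within $1/20$ of some $m\theta$ modulo $2\pi$, with $1\le m\le M$. Let $\kappa_{n,m}$ be the cancellation density of $(g_n^m,O_n,B_n)$. By Lemmas~\ref{mass} and~\ref{flat}(2), each of the following conditions fails for at most a quarter of the points $b\in O_n$:

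(1) $U_b$ has at most $24$ slits;

(2) $Z_b(U_b)$ contains at most $8\nu M$ points of $V(g_n^M)$;

(3) $\sum_{m\le M}\int_{Z_b(U_b)}\kappa_{n,m}\le16\pi M^2\re\tau_n$.

Choose $b=b_n$ satisfying all three, and write $Z_n=Z_{b_n}$. Translate the coordinate so that a leftmost tip is at $w=0$. Then $Z_n$ is defined and injective on the half-cylinder $\re w<0$.

Put $r=1/30$. By (1) and the choice of $M$, there is $m\le M$ such that the strip $|\im w-m\theta|<2r$ is free of slits. Passing to a subsequence, we assume that $m$ does not depend on $n$. Put $a=im\theta$.

Let $\psi_n$ be the solution of $g_n^m\circ\psi_n=Z_n$ given far to the left by the inverse branch fixing $b_n$. There
\begin{equation}\label{W}
\psi_n=Z_n\circ W_n,\qquad W_n'=\sqrt{A_n},
\end{equation}
where $W_n(w)-w\to-m\tau_n$ as $\re w\to-\infty$.

\paragraph{Continuation up to the tip.}
Let $x_n\le0$ be maximal such that $\psi_n$ extends holomorphically to the half-cylinder $\re w<x_n$. The function $Q_n=1-A_n$ is holomorphic in $e^w$ and vanishes at $e^w=0$. So it has mean zero on every circle $\re w={\rm const}$. By~(\ref{point}) and (3),
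\begin{equation}\label{L1}
\int_{\re w<x_n}|Q_n|\le\int_{\re w<x_n}Z_n^*\kappa_{n,m}\to0 .
\end{equation}

We claim that $x_n\to0$. Otherwise $x_n\le-2r'$ along a subsequence, for some $r'\in(0,r)$. By maximality, there is a point of the circle $\re w=x_n$ across which $\psi_n$ does not extend. But by (2), (3) and~(\ref{L1}), Lemma~\ref{ext} applies to the disk of radius $2r'$ about this point. This contradiction proves the claim.

Now apply Lemma~\ref{ext} to the disk $D(a+x_n,2r)$. For large $n$, $\psi_n$ extends to $D(a,r/2)$, and $A_n\to1$ uniformly there.

\paragraph{End of the proof.}
By~(\ref{L1}) and the Schwarz lemma, $|Q_n|\le o(1)e^{\re w}$ for $\re w\le-r/8$. Hence $W_n(w)\to w-a$ uniformly on this set, and~(\ref{W}) holds on it for large $n$. Continue $W_n$ to $D(a,r/2)$ as a primitive of $\sqrt{A_n}$. It converges uniformly to $w-a$ there as well.

For large $n$, $W_n$ therefore has an inverse on $D(0,r/3)$ which is close to $u\mapsto u+a$. The identity
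$$\psi_n(W_n^{-1}(u))=Z_n(u)$$
holds near $u=-r/4$, and so in the whole left half of $D(0,r/3)$.

Let $u\to0$ along the negative axis, and put $w_*=W_n^{-1}(0)$. By Lemma~\ref{flat}(1), the point $\psi_n(w_*)$ is a zero of $B_n$ or is $\infty$. It is finite, so $A_n(w_*)=0$. This contradicts $A_n\to1$ on $D(a,r/2)$, and completes the proof of Theorem~\ref{triple}. \qed

\end{document}
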